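# Beating Factor Two for Euclidean $k$-Center in the Plane via Contracted Supports

Claude

*Autonomous unpublished manuscript*

## Abstract

Given $n$ points in the plane, the *Euclidean $k$-center problem* asks for $k$ disks of the smallest common radius that cover all the points. A greedy 2-approximation has been known since 1985. Feder and Greene [STOC 1988] proved that ratios below $1.822$ are NP-hard to achieve, and that $2$ is optimal under the $L_1$ and $L_\infty$ norms. Whether the factor $2$ can be improved under the Euclidean norm has remained open.

We give a deterministic polynomial-time $(2-\delta)$-approximation for an absolute constant $\delta>0$, using at most $k$ disks. The algorithm is a local search over disks of two radii. We analyze it on a planar support, obtained by the Voronoi contraction of Browne and Chang [2026]. There are two new ingredients:

1. We show that an arbitrarily long unbranched path of the exchange graph can be swapped in one move. Such paths can then be contracted in the support, so the separator error depends only on the amount of branching.
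2. We show that branching lets the larger disks save a whole disk. This removes the additive error that usually comes with local search.

## 1 Introduction

Covering a point set by few small balls is among the most basic forms of clustering. In the **Euclidean $k$-center problem** we are given a set $X$ of $n$ points in $\mathbb R^2$ and an integer $k$. We must place $k$ centers anywhere in the plane so as to minimize the largest distance from a point of $X$ to its nearest center.

**The role of the factor two.** Gonzalez [Gon85] and Hochbaum and Shmoys [HS85] gave 2-approximations that work in every metric space. Both rest on one observation: a ball of radius $2r$ around an input point contains every ball of radius $r$ that contains the point. In general metrics no better ratio is possible unless P = NP [HN79]. Feder and Greene [FG88] showed that the same holds in the plane under the $L_1$ and $L_\infty$ norms. For the Euclidean plane their reduction gives only $1.822$, and no polynomial-time algorithm was known to exploit the difference.

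**More disks or more time.** The problem becomes easier once a requirement is relaxed. Shifting [HM85] covers $X$ at the optimal radius with $(1+\varepsilon)k$ disks. Agarwal and Procopiuc [AP02] gave a $(1+\varepsilon)$-approximation whose running time is exponential in $\sqrt k$. Bandyapadhyay, Friggstad, and Mousavi [BFM22] obtained ratio $1.93$ in any dimension, with a factor $2^{O(k\log k)}$ in the running time. To the best of our knowledge, $2$ has remained the best ratio achievable in polynomial time with $k$ disks.

**Our contribution.** We show that the factor two is not optimal.

**Theorem 1.** *There are an absolute constant $\delta>0$ and a deterministic polynomial-time algorithm that, given $X\subset\mathbb R^2$ and $k$, covers $X$ by at most $k$ disks whose radius is at most $2-\delta$ times the optimum.*

Our $\delta$ is extremely small, and the degree of the polynomial is large. We do not determine the optimal ratio.

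### 1.1 Techniques

Scale the input so that the optimal radius is $1$. Local search for covering by unit disks is analyzed by comparing the current solution with an optimal one on a planar exchange graph [MR10, CH12]. Planar separators then bound the difference by $\varepsilon k$ disks. We cannot afford even one extra disk, but we may use disks of radius $2-\delta$.

**Challenge 1: Long chains.** Take $2k$ collinear points at spacing $2$. No disk of radius below $2$ covers three of them, so the larger radius is useless. A cover that pairs the points in the wrong phase wastes one disk, and no swap of bounded size repairs it.

We therefore allow moves that replace entire chains. These are found in polynomial time because a chain that admits no easy improvement is rigid enough to be traced from one end. Following Browne and Chang [BC26], we obtain a planar support by contracting Voronoi cells. Chains are paths in this support, so we can contract them as well. The separator error then depends on the number $b$ of special vertices (branch vertices, endpoints, and large disks), however large $k$ is.

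**Challenge 2: Removing the remaining error.** Two intersecting unit disks fit in one disk of radius $2-\delta$ unless they are nearly tangent. In that case only a tiny cap is missed. We use this to delete a disk of the current solution and hand its points to nearby disks.

A counting argument finds a disk whose deletion leaves just one cap. We push the cap along a path of tangencies until it meets a branching, where another disk can absorb it. The delicate case is that this other disk has already been used by the path. An inequality in the Euclidean plane resolves it.

A disk that has been enlarged cannot be enlarged again, so our objective charges a small penalty for large disks. If large disks are frequent, the separator argument finds an improving move. If they are rare, the deletion argument finds one.

## 2 Terminology and the Local Search

All disks are closed. We write $c_D$ for the center of a disk $D$, and $\mathsf D(p,r)$ for the disk with center $p$ and radius $r$. The algorithm has three absolute constants $\lambda,C,\delta$, chosen in this order, with $1/\lambda$ an integer.

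A disk is **small** if its radius is $1$, and **large** if its radius is $2-\delta$. The **cost** of a family $F$ of such disks is
$$\Phi(F)=|F|+\lambda\cdot(\text{number of large disks in }F).$$
A **cover** is a family $S$ of small and large disks, together with an assignment of each point of $X$ to a disk that contains it. The points assigned to $\ell\in S$ form its **cell** $X_\ell$.

**Tracks.** Let $\ell\in S$ be small and let $a\in X_\ell$. Put $q=2a-c_\ell$ and $x=3a-2c_\ell$. If a unit disk is tangent to $\ell$ at $a$, then $q$ is its center and $x$ is its point opposite to $a$.

Among the small disks of $S$ with center within distance $1.01$ of $x$, let $\ell'$ have its center nearest to $q$. Let $a'$ be a point of $X_{\ell'}$ farthest from $q$. Ties are broken by a fixed order. We call $(\ell',a')$, if it exists, the **successor** of $(\ell,a)$.

A **track** is a sequence of distinct disks obtained by starting from some pair and repeatedly taking successors. There are at most $n^2$ tracks.

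**Moves.** A move specifies at most $C$ disks to be removed *explicitly*, at most $C$ disks to be inserted *explicitly*, and at most $C$ tracks. The tracks are disjoint from each other and from the explicitly removed disks. Their disks are removed as well. The move is **valid** if two conditions hold.

- **(M1)** The cell of each explicitly removed disk is covered by the explicitly inserted disks and the disks that stay.
- **(M2)** For each chosen track $\ell_1,\dots,\ell_m$ there are small disks $o_0,\dots,o_m$ with $X_{\ell_i}\subseteq o_{i-1}\cup o_i$ for all $i$, where $o_0$ and $o_m$ are explicitly inserted.

Applying the move also inserts $o_1,\dots,o_{m-1}$ for each track, and then reassigns the points arbitrarily. The algorithm starts with one small disk at each point, and applies valid moves as long as they lower the cost.

**Theorem 2 (Local Optimum).** *If no valid move lowers the cost of a cover $S$, then $|S|$ is at most the minimum number of unit disks that cover $X$.*

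Theorem 1 follows from this in Appendix A. For the rest of the paper, let $S$ be as in Theorem 2 and let $O$ be a minimum cover by unit disks. Suppose for contradiction that $|S|>|O|$. With $\Delta=81$, three properties are immediate.

- **(S1)** Every cell is nonempty.
- **(S2)** The centers of two small disks of $S$ are more than $2-2\delta$ apart. Otherwise one large disk could replace both.
- **(S3)** Every disk of radius $4$ contains at most $\Delta$ centers of $S$ and at most $\Delta$ centers of $O$. Indeed, the corresponding disks lie in a square of side $12$, which $81$ unit disks cover.

**The exchange graph.** Join a disk of $S$ to a disk of $O$ if they intersect. Choose an inclusion-minimal set $A\subseteq S$ whose neighborhood $B\subseteq O$ satisfies $|B|<|A|$. Let $\Gamma$ be the bipartite graph induced on $A\cup B$. Degrees and neighbors always refer to $\Gamma$.

All degrees are at most $\Delta$, and each cell $X_\ell$ with $\ell\in A$ is covered by the neighbors of $\ell$. Minimality gives $|A|=|B|+1$ and
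$$\text{every nonempty }B'\subseteq B\text{ has at least }|B'|+1\text{ neighbors.}\tag{1}$$
To see (1), note that otherwise deleting the neighbors of $B'$ from $A$ would leave a smaller set with the defining property of $A$. By (S1), $\Gamma$ has no isolated vertex.

We single out some vertices of $\Gamma$.

- A vertex is **special** if it is a large disk or its degree is not $2$.
- A disk $\ell\in A$ is **crowded** if it has degree at least $3$ and two of its neighbors have centers at distance at most $1/2$.
- A vertex is **bad** if it is large or crowded.

Let $b$ and $\beta$ be the numbers of special and bad vertices. The non-special vertices induce disjoint paths, which we call **wires**. (A cycle of them would violate (1).) In particular $b\ge1$.

**Theorem 3 (Bad Disks Are Rare).** *For all $\gamma>0$ and $\lambda\le1/(4\Delta)$, if $C$ is large enough and $\delta$ is small enough, then $\beta<\gamma b$.*

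**Theorem 4 (Bad Disks Are Frequent).** *There are absolute constants $\gamma,\lambda_0>0$ such that, if $\lambda\le\lambda_0$, $C$ is large enough, and $\delta$ is small enough, then $\beta\ge\gamma b$.*

The two theorems contradict each other, which proves Theorem 2. We prove them in Sections 3 and 4.

**Geometric notation.** We write $p\approx q$ if $|p-q|$ is at most an input-independent function of $\delta$ that tends to $0$ with $\delta$. For a set, $Y\approx p$ means that this holds for each of its points. Inequalities with such an error are written $\lesssim$ and $\gtrsim$. We often use that near-equality in the triangle inequality forces points at bounded distances to be nearly collinear.

For an edge $e=(o,\ell)$ with $\ell$ small, define
$$u(e)=\tfrac12(c_\ell-c_o),\qquad m(e)=\tfrac12(c_\ell+c_o),\qquad \mathrm{fr}(e)=c_\ell+u(e),\qquad \mathrm{bk}(e)=c_o-u(e).$$
When the two disks are tangent, the **front point** $\mathrm{fr}(e)$ and the **back point** $\mathrm{bk}(e)$ are the two ends of their union.

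**Lemma 5 (Leaning).** *Let $|p-q|\le2$, let $m$ be the midpoint of $pq$, and let $\delta\le\eta\le1/4$. There is a large disk $L_\eta(p,q)$ containing $\mathsf D(p,1+\eta)$ and $\mathsf D(m,2-3\eta)$. Moreover, if $|y-q|\le1+\eta$ and $|y-m|\ge2-3\eta$, then*
$$|p-q|\ge2-8\eta\qquad\text{and}\qquad\bigl|y-\tfrac12(3q-p)\bigr|\le4\sqrt\eta .$$

The proof is in Appendix A. We also use the following simple fact. If $Y\approx y$ and $|p-y|\le3-\kappa$ for a constant $\kappa>0$, then one large disk contains both $Y$ and any disk of radius $\approx1$ around $p$.

### 2.1 Applications

Together with [FG88], Theorem 1 separates the Euclidean norm from $L_1$ and $L_\infty$ with respect to the approximability of $k$-center in the plane, unless P = NP. The proof uses both planarity and the freedom to place centers anywhere. It makes no claim about higher dimensions, or about centers restricted to $X$.

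### 2.2 Related Work on Supports and Local Search

The separator analysis of geometric local search is due to Mustafa and Ray [MR10] and Chan and Har-Peled [CH12]. Planar supports and exchange graphs for disks appear in [PR08, GP10, RR20]. We use the construction of Browne and Chang [BC26], which obtains a support as a minor of an underlying graph.

Optimizing a modified objective is the non-oblivious local search of Khanna, Motwani, Sudan, and Vazirani [KMSV98]. Nagarajan, Schieber, and Shachnai [NSS20] beat the metric bound for the related Euclidean $k$-supplier problem by a reduction to edge cover. Our wires play a role similar to the alternating paths of that reduction.

## 3 Exchanges on a Contracted Support

An **exchange** removes a set $R\subseteq S$ and inserts a family $I$ of small and large disks, so that $(S\setminus R)\cup I$ covers $X$. It has **size** at most $s$ if $R\cup I$ can be partitioned into at most $s$ parts, each a single disk or a subpath of a wire. We require the cells of $R\setminus A$ to be covered by single disks of $I$.

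We first show that exchanges of bounded size can be carried out by moves. We then extract one from the support.

### 3.1 Tracing a Wire

After dropping at most two end vertices, write a wire as $\ell_0,o_0,\ell_1,\dots,o_m,\ell_{m+1}$. For $1\le i\le m$ we have $X_{\ell_i}\subseteq o_{i-1}\cup o_i$.

Call such an index $i$ a **forward stop** if there is a small disk $h\in S\setminus\{\ell_i\}$ that meets $o_i$, such that two large disks cover $X_{\ell_i}\cup o_{i-1}\cup h$. We call $h$ a **helper** of the stop. It is either $\ell_{i+1}$ or a disk outside $A$. **Backward stops** are defined by reversing the wire.

A **run** is a subpath $o_{i-1},\ell_i,\dots,\ell_j,o_j$ with $1\le i\le j\le m$ that contains no forward stop, or contains no backward stop.

**Lemma 6.** *Suppose that no index in $[i,j]$ is a forward stop, and that $X_{\ell_s}\not\subseteq o_s$ for all $s\in[i,j]$. Then $\ell_j,\ell_{j-1},\dots,\ell_i$ is a track.*

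*Proof.* Fix $s$ with $i\le s<j$. Write $u=u(o_{s-1},\ell_s)$, $u'=u(o_s,\ell_{s+1})$, and $f=\mathrm{fr}(o_{s-1},\ell_s)$. Let $Y=X_{\ell_s}\setminus L_\delta(c_{o_{s-1}},c_{\ell_s})$.

Since $s$ is not a stop, $Y$ is nonempty. Lemma 5 gives $|u|\approx1$ and $Y\approx f$, and clearly $Y\subseteq o_s$.

Let $h\ne\ell_s$ be any small disk of $S$ that meets $o_s$. No large disk contains $Y\cup h$, so $|c_h-f|\gtrsim3$. On the other hand $|f-c_{o_s}|\lesssim1$ and $|c_h-c_{o_s}|\le2$. Hence $|f-c_{o_s}|\approx1$ and $c_h\approx f+3(c_{o_s}-f)$. By (S2) there is only one such $h$, namely $\ell_{s+1}$. Consequently
$$|u'|\approx1,\qquad c_{o_s}\approx f+u',\qquad c_{\ell_{s+1}}\approx f+3u'.$$

We claim that for every $a\in X_{\ell_{s+1}}\cap o_s$, the successor of $(\ell_{s+1},a)$ is $(\ell_s,a')$ with $a'\in o_{s-1}$. The lemma then follows by starting from a point of $X_{\ell_j}\setminus o_j$.

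The disks $o_s$ and $\ell_{s+1}$ are nearly tangent, so $a\approx f+2u'$. The points in the definition of the successor therefore satisfy $q\approx c_{o_s}$ and $x\approx f$. In particular $\ell_s$ is a candidate and $\ell_{s+1}$ is not.

Suppose $h$ is another candidate. It does not meet $o_s$, so $|c_h-q|\gtrsim2$. Also $|c_h-x|\le1.01$ and $|x-q|\approx1$. The parallelogram law gives $|(c_h-x)-(x-q)|<0.21$. In the same way, (S2) and $|c_{\ell_s}-x|\approx1$ give $|(c_h-x)+(c_{\ell_s}-x)|<0.21$. Thus $|c_{\ell_s}-q|<0.42$, and the rule prefers $\ell_s$ to $h$.

It remains to locate $a'$. The disk $o_{s-1}$ has degree $2$, so it does not meet $\ell_{s+1}$. Their centers differ by $\approx3(u+u')$, so $|u+u'|\gtrsim2/3$. The nonempty set $X_{\ell_s}\setminus o_s$ lies in $o_{s-1}\cap\ell_s\approx f-2u$. Its distance from $q$ is therefore
$$\approx|2u+u'|\approx\sqrt{1+2|u+u'|^2}\gtrsim\sqrt{17}/3>1.3 .$$
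All points of $o_s$ are within distance $\approx1$ of $q$. So the farthest point $a'$ lies outside $o_s$, and hence in $o_{s-1}$. ∎

**Lemma 7.** *If an exchange is partitioned into at most $C/5$ parts, each a single disk or a run, then some valid move changes the cost by the same amount.*

*Proof.* Make all single disks explicit. Consider a run, and by symmetry write it as $o_{i-1},\ell_i,\dots,\ell_j,o_j$ with no forward stop. Its inner disks $o_i,\dots,o_{j-1}$ meet no disk of $A$ outside the run. They are therefore not needed to cover the cell of any single disk.

If no $s\in[i,j]$ has $X_{\ell_s}\subseteq o_s$, use the track from Lemma 6, and insert $o_{i-1}$ and $o_j$ explicitly.

Otherwise let $s\le s'$ be the first and last such indices. By Lemma 6, the disks $\ell_{s-1},\dots,\ell_i$ and the disks $\ell_j,\dots,\ell_{s'+1}$ form two tracks, possibly empty. Use them, insert $o_{i-1},o_{s-1},o_{s'},o_j$ explicitly, and remove $\ell_{s'}$ explicitly. Keep $\ell_s,\dots,\ell_{s'-1}$ instead of inserting $o_s,\dots,o_{s'-1}$. All these disks are small, so the cost is the same. ∎

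**Lemma 8.** *Every wire can be partitioned into $O(\Delta)$ runs and single vertices. Hence, for every fixed $s$, if $C$ is large enough then no exchange of size at most $s$ lowers the cost.*

*Proof.* The claim is clear if the wire has fewer than $\Delta+2$ backward stops. Otherwise let $p$ be backward stop number $\Delta+2$. It suffices to show that there is no forward stop after $p$.

Suppose $j>p$ is the first one, and let $h'$ be its helper. The disk $h'$ meets at most $\Delta$ disks of $O$. So one of the first $\Delta+1$ backward stops, say $i$, has a helper $h\ne h'$. Note that $j\ge i+2$.

Remove $h,h',\ell_i,\dots,\ell_j$. Insert $o_{i+1},\dots,o_{j-2}$ and the four large disks provided by the two stops, which cover $X_{\ell_i}$, $X_{\ell_j}$, $o_i$, $o_{j-1}$, $h$, and $h'$. This exchange changes the cost by $-1+4\lambda<0$.

There are at most $\Delta+2$ backward stops up to $p$, and no forward stops strictly between $p$ and $j$. The exchange thus consists of $O(\Delta)$ runs and single disks. Lemma 7 contradicts the local optimality of $S$.

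The second statement follows by splitting each subpath into runs and single vertices, and applying Lemma 7 again. ∎

### 3.2 Contracting the Support

The next lemma is the support theorem of [BC26], specialized to our disks. We include its short proof.

**Lemma 9 (Support).** *For every finite family $F$ of small and large disks there is a planar graph on $F$ in which, for each $x\in X$, the disks containing $x$ induce a connected subgraph.*

*Proof.* Draw a segment from each center to every point of $X$ in its disk. Turn the drawing into a plane graph with Euclidean edge lengths. For a disk of radius $r$, attach a new leaf to its center by an edge of length $2-r$. A point of $X$ lies in the disk exactly when its graph distance from this leaf is at most $2$.

Assign every vertex to its nearest new leaf, breaking ties by a fixed order. The resulting Voronoi cells are connected. Contracting them gives a planar graph on $F$.

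Let $x$ lie in $D\in F$, and follow a shortest path from the leaf of $D$ to $x$. Each vertex on this path is assigned to a leaf that is at least as close to $x$ as the leaf of $D$. The path therefore visits only cells of disks containing $x$, and it ends in the cell containing $x$. ∎

*Proof of Theorem 3.* Suppose $\beta\ge\gamma b$. Each crowded disk proposes a pair of its neighbors whose centers are within $1/2$. Greedily select disjoint proposed pairs. This gives at least one pair for every $2\Delta$ crowded disks.

Replace each selected pair by a large disk concentric with one of its members. This disk contains both members. Let $B^*$ be the resulting family. Since $|B|<|A|$ and $(1-\lambda)/(2\Delta)\ge\lambda$,
$$\Phi(B^*)-\Phi(A)\le-\lambda\beta .$$

Apply Lemma 9 to $A\cup B^*$. Keep only the edges that join a disk of $A$ to an intersecting disk of $B^*$, and call the result $H$. By (S3), its degrees are at most $\Delta$.

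**Mark** the special vertices, the new large disks, and the disks of $A$ that meet a new large disk. At most $(\Delta+2)b$ vertices are marked. Every unmarked vertex lies on a wire, and its edges in $H$ are edges of $\Gamma$.

Contract each path of unmarked vertices into a marked neighbor, or delete it if it has none. This gives a planar graph on the marked vertices.

A planar graph on $v$ vertices has a set of $O(v/\sqrt t)$ vertices whose removal leaves components with at most $t$ vertices [LT80]. So there is a set $\Sigma$ of $O(\Delta b/\sqrt t)$ marked vertices such that every component of $H-\Sigma$ has at most $t$ marked vertices.

For a component $K$, remove $A\cap K$ and insert its neighborhood in $H$. This is an exchange. Indeed, a point in a removed cell lies in a disk of $A$ and in a disk of $B^*$. By Lemma 9 it lies in both ends of some edge of $H$. Either the end in $A$ stays, or the end in $B^*$ is inserted. The exchange has size $O(\Delta t)$.

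A disk outside $\Sigma$ takes part in at most one of these exchanges. A disk of $B^*\cap\Sigma$ is inserted in at most $\Delta$ of them. The cost changes therefore sum to at most
$$\Phi(B^*)-\Phi(A)+2(\Delta+1)|\Sigma|\le-\lambda\gamma b+O(\Delta^2b/\sqrt t).$$
This is negative for a large enough constant $t$. Some exchange then lowers the cost, contradicting Lemma 8. ∎

## 4 Deleting a Disk

We now show that a disk can be saved when bad vertices are rare. Let $Z$ be the set of vertices of $B$ with degree at least $3$. By (1), all other vertices of $B$ have degree exactly $2$.

*Proof of Theorem 4.* We use three lemmas from the subsections below. Suppose $\beta<\gamma b$, where $\gamma\le1/2$. Lemma 10 provides a set $W\subseteq A$ of at least $b/(8\Delta^2)$ candidates for deletion.

For each candidate we run a procedure that follows a path in $\Gamma$, called its *trail*. The procedure is abandoned if the trail comes near a bad vertex or collects $N$ special vertices, where $N$ is an absolute constant.

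By Lemma 13, for suitable absolute constants $N$ and $\gamma$, the procedure is not abandoned for some candidate. By Lemma 12, it then produces an exchange of size $O(N+\Delta)$ that lowers the number of disks by one and inserts at most $2N+2\Delta+3$ large disks. For $\lambda\le\lambda_0=1/(2N+2\Delta+4)$ this lowers the cost, contradicting Lemma 8. ∎

### 4.1 Choosing the Disk

We use a theorem of Lovász [Lov70]: if a bipartite graph satisfies (1), then one can choose two neighbors of each $o\in B$ so that the chosen pairs form a forest on $A$.

Since $|A|=|B|+1$, this forest is a spanning tree, with edges labeled by $B$. We call any such tree a **representing tree**. The two edges of $\Gamma$ from $o$ to its chosen neighbors are the **darts** at $o$.

Outside $Z$ the choice is forced. Hence $\Gamma-Z$ has exactly $|Z|+1$ components, and each is a tree.

Put $\theta=4\sqrt\delta$. An edge $e=(o,\ell)$ is **tight** if $\ell$ is small and $|c_o-c_\ell|\ge2-8\delta$. A tight edge is **owned** by $w$ if $w$ is the only neighbor of $o$ whose center is within distance $1+\theta$ of $\mathrm{bk}(e)$. Its owner cannot be $\ell$. Given a representing tree, the **load** of $w\in A$ is the number of darts it owns.

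**Lemma 10.** *If $\beta\le b/2$, there are a representing tree and a set $W\subseteq A$ of at least $b/(8\Delta^2)$ vertices of load at most one, such that one of the following holds:*

1. *every vertex of $W$ has degree one;*
2. *every component of $\Gamma-Z$ contains at most one vertex of $W$.*

*Proof.* Call a component of $\Gamma-Z$ **light** if it has a vertex of $A$ with load at most one. Choose a representing tree that maximizes the number $L$ of light components. Fix one such vertex as the **representative** of each light component. We claim that
$$|Z|\le(\Delta+6)L.\tag{2}$$

For a component $T$, let $z(T)$ be the number of darts at $Z$ that are owned by vertices of $T$. Let $U$ be the number of darts at $Z$ that have no owner. As there are $2|Z|$ darts at $Z$ and $|Z|+1$ components,
$$U+\sum_{T\text{ light}}z(T)+\sum_{T\text{ not light}}(z(T)-2)=2L-2.\tag{3}$$
A component with $p$ vertices of $A$ has $p-1$ vertices of $B$, which carry $2(p-1)$ darts. So if $T$ is not light,
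$$0\le\sum_{w\in A\cap T}(\mathrm{load}(w)-2)\le z(T)-2 .$$
In such a component, vertices of load at least $3$ own at most $3(z(T)-2)$ darts in total.

Call a dart at $Z$ **typical** if its owner has load exactly $2$ and lies in a component that is not light. By (3), at most $6L$ darts at $Z$ are not typical. At most $\Delta L$ vertices of $Z$ are adjacent to a representative. So if (2) fails, some $o\in Z$ has two typical darts and is adjacent to no representative.

Choose a third neighbor $h$ of $o$, such that $(o,h)$ has no owner if this is possible. Deleting the tree edge labeled $o$ splits the tree in two. Let $\ell$ be the end of that edge on the same side as $h$. Replacing the dart $(o,\ell)$ by $(o,h)$ gives another representing tree.

Let $w$ be the owner of $(o,\ell)$. We check that $w$ does not own $(o,h)$. If it did, then by the choice of $h$ all edges at $o$ would have owners, and so would be tight. Since $(o,w)$ is then tight, owning $(o,\ell)$ forces $c_w\approx2c_o-c_\ell$. Likewise $c_w\approx2c_o-c_h$. Thus $c_\ell\approx c_h$, contradicting (S2).

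So the load of $w$ drops to one, and the load of every representative is unchanged. This increases $L$, a contradiction. We have proved (2).

Let $n_1$ and $n_3$ count the vertices of $A$ of degree one and of degree at least three. Let $n_1'$ count the degree-one vertices whose neighbor is not in $Z$. These have load at most one.

Counting edges from both sides gives $\sum_{A}(\deg-2)=\sum_B(\deg-2)-2$, so $n_3\le n_1+\Delta|Z|$. Also $n_1\le n_1'+\Delta|Z|$. Therefore
$$b\le\beta+n_1+n_3+|Z|\le b/2+2n_1'+(3\Delta+1)(\Delta+6)L .$$
With $\Delta=81$, this gives $\max(n_1',L)\ge b/(8\Delta^2)$. Take $W$ to be either the $n_1'$ vertices of degree one or the $L$ representatives. ∎

### 4.2 Pushing the Last Cap

The following inequality handles a trail that touches itself. Its proof is in Appendix A.

**Lemma 11 (Self-Contact).** *There is a constant $\kappa>0$ with the following property. Let $u,u'$ be unit vectors, and let $c,p$ be points with $|c-p|\le2$. Put $x=p-u'$ and $y=p+2u'$. Then at least one of the following holds:*
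$$\begin{array}{ll}\text{(a) }|x-(c-u)|\le2-\kappa,&\text{(b) }|x-(c+u)|\le2-\kappa,\\[2pt]\text{(c) }|y-(c+u)|\le3-\kappa,&\text{(d) }|y-(c-3u)|\le3-\kappa.\end{array}$$

Fix $w\in W$ and root the representing tree at $w$. For $o\in B$, let $\mu(o)$ be the end of its tree edge farther from $w$. Then $\mu$ is a bijection from $B$ to $A\setminus\{w\}$. The disks $\mu(o)$ with $o$ adjacent to $w$ are the **partners** of $w$.

A vertex is **unsafe** if its distance in $\Gamma$ from a bad vertex is at most $2$. We abandon $w$ if it is unsafe.

For a small disk $\ell=\mu(o)$, define its **default disk** $E_\ell=L_\eta(c_\ell,c_o)$, where $\eta=\delta$ if $\ell$ is a partner and $\eta=2\theta$ otherwise.

**Distributing the cell of $w$.** Assign each point of $X_w$ to a neighbor of $w$ that contains it. Consider a neighbor $o$ such that $w$ does not own $e=(o,\mu(o))$.

Suppose some points assigned to $o$ lie outside $E_{\mu(o)}$. By Lemma 5, the edge $e$ is tight and these points are within $\theta$ of $\mathrm{bk}(e)$. So $c_w$ is within $1+\theta$ of $\mathrm{bk}(e)$. As $w$ is not the owner, the same holds for another neighbor $h$ of $o$. We move these points to the cell of $h$, and call $h$ a **host**.

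Write $X'_\ell$ for the resulting cells. For each small $\ell\in A\setminus\{w\}$, the cell $X'_\ell$ lies in $\mathsf D(c_\ell,1+2\theta)$ and is covered by the neighbors of $\ell$.

We also have $X'_\ell\subseteq E_\ell$. This needs an argument only when $\ell=\mu(o')$ is both a partner and a host. In that case (S2) places each moved point at $\approx(c_w+c_\ell)/2$. Since $|c_w-c_{o'}|\le2$, the point is within distance $\lesssim1$ of $m(o',\ell)$, and so lies in $E_\ell$.

Since $w$ has load at most one, it owns at most one edge of the form $(o,\mu(o))$. If it owns none, its trail is empty. Otherwise call this edge $e_1=(o_1,\ell_1)$ and put $\eta_1=2\theta$.

**Following the trail.** Given $e_i=(o_i,\ell_i)$ and $\eta_i$, perform the following steps.

1. Abandon $w$ if $\ell_i$ is unsafe, or if $o_1,\ell_1,\dots,o_i,\ell_i$ include at least $N$ special vertices.
2. Put $D_i=L_{\eta_i}(c_{o_i},c_{\ell_i})$ and $Y_i=X'_{\ell_i}\setminus(D_i\cup o_1\cup\dots\cup o_i)$. Stop if $Y_i$ is empty.
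3. Choose a neighbor $o_{i+1}$ of $\ell_i$ that meets $Y_i$. Put $\ell_{i+1}=\mu(o_{i+1})$ and $e_{i+1}=(o_{i+1},\ell_{i+1})$. Put $\eta_{i+1}=2\theta$ if $\ell_i$ has degree $2$, and $\eta_{i+1}=8\sqrt{\eta_i}$ otherwise. Stop if $Y_i\subseteq E_{\ell_{i+1}}$.
4. Stop if $o_{i+1}\in Z$ and none of its neighbors is $w$ or a partner. Otherwise continue with $e_{i+1}$.

The **trail** consists of the edges $e_i$ for which Step 1 is executed. The disks $o_i$ are distinct by the definition of $Y_i$, so the disks $\ell_i$ are distinct as well, and the procedure terminates.

At most $N$ square roots are taken, so $2\theta\le\eta_i\le64\,\theta^{2^{-N}}$. Hence $\eta_i\approx0$ for all $i$.

Suppose $Y_i$ is nonempty. Lemma 5 gives $|u(e_i)|\approx1$ and places $Y_i$ within $4\sqrt{\eta_i}$ of $\mathrm{fr}(e_i)$. If $\ell_i$ has degree $2$, then moreover $Y_i\subseteq o_{i+1}$. In both cases
$$Y_i\subseteq\mathsf D(c_{o_{i+1}},1+\eta_{i+1}).\tag{4}$$
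If Step 3 does not stop, some point of $Y_i$ is at distance more than $2-3\eta_{i+1}$ from $m(e_{i+1})$. Applying Lemma 5 with the two centers interchanged gives
$$|u(e_{i+1})|\approx1\qquad\text{and}\qquad Y_i\approx\mathrm{fr}(e_i)\approx\mathrm{bk}(e_{i+1}).\tag{5}$$

**Lemma 12.** *If $w$ is not abandoned, there is an exchange of size $O(N+\Delta)$ that lowers the number of disks by one and inserts at most $2N+2\Delta+3$ large disks.*

*Proof.* If the trail is empty, remove $w$ and replace all partners and hosts by their default disks. So assume that the procedure stops while processing $e_i$.

We first find an index $p$ with $1\le p\le i$ for which one of the following holds.

- $Y_p$ is empty.
- $Y_p\subseteq D_j$ for some $j<p$ such that $\ell_j$ has degree at least $3$.
- $Y_p\cup X'_h$ lies in one large disk, for some small $h\in A\setminus\{w,\ell_1,\dots,\ell_p\}$. If $h$ is a partner, that disk is $E_h$. We call $h$ the **absorber**.

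For a stop in Step 2 or Step 3, take $p=i$.

For a stop in Step 4, write $u'=u(e_{i+1})$ and $x=\mathrm{bk}(e_{i+1})$. Let $h$ be a neighbor of $o_{i+1}$ other than $\ell_i$ and $\ell_{i+1}$. All three disks are small, and none of them is $w$ or a partner.

*Case 1: $h$ is not on the trail.* Put $v=c_h-c_{o_{i+1}}$. Then $|v|\le2$, and (S2) gives $|v-2u'|\gtrsim2$. Hence $v\cdot u'\lesssim1$ and
$$|c_h-x|=|v+u'|\lesssim\sqrt7<3 .$$
Since $Y_i\approx x$, we can take $p=i$ with absorber $h$.

*Case 2: $h=\ell_j$ with $j<i$.* Here $j\ge2$, because $\ell_1$ is a partner. Apply Lemma 11 to the centers of $\ell_j$ and $o_{i+1}$, and to the normalized vectors $u(e_j)$ and $u'$. Up to errors $\approx0$, its four alternatives read as follows.

- **(a)** $|x-m(e_j)|\le2-\kappa$. Then $Y_i\subseteq D_j$, and $\ell_j$ has the three neighbors $o_j,o_{j+1},o_{i+1}$. Take $p=i$.
- **(b)** $|x-\mathrm{fr}(e_j)|\le2-\kappa$. Since $|x-c_{\ell_i}|\approx1$, the center of $\ell_i$ is within $3-\kappa/2$ of $\mathrm{fr}(e_j)\approx Y_j$. Take $p=j$ with absorber $\ell_i$.
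- **(c)** $|c_{\ell_{i+1}}-\mathrm{fr}(e_j)|\le3-\kappa$. Take $p=j$ with absorber $\ell_{i+1}$.
- **(d)** $|c_{\ell_{i+1}}-\mathrm{bk}(e_j)|\le3-\kappa$. By (5), $Y_{j-1}\approx\mathrm{bk}(e_j)$. Take $p=j-1$ with absorber $\ell_{i+1}$.

We now build the exchange. Remove $w$, the disks $\ell_1,\dots,\ell_p$, all partners and hosts, and the absorber if there is one. Insert exactly one disk for each removed disk other than $w$:

- For $\ell_s$ with $s\le p$, insert $o_s$ if $1<s<p$ and both $\ell_{s-1}$ and $\ell_s$ have degree $2$. Otherwise insert $D_s$.
- For the absorber, insert the large disk found above.
- For each remaining partner or host, insert its default disk.

The disk inserted for $\ell_s$ contains $o_s$. For $s>1$ it also contains $Y_{s-1}$, by (4) and the sentence preceding it. The set $Y_p$ is covered by the choice of $p$. (In the second alternative, $D_j$ is inserted because $\ell_j$ has degree at least $3$.)

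It follows that every cell $X'_{\ell_s}$ is covered. If $o_s$ was inserted, the cell lies in $o_s\cup o_{s+1}$. Otherwise it lies in $D_s\cup o_1\cup\dots\cup o_s\cup Y_s$. The cells of the other removed disks besides $w$ lie in their replacements.

Finally, consider a point remaining in the cell of $w$, assigned to a neighbor $o$. If $o\in\{o_1,\dots,o_p\}$, then all of $o$ is covered. Otherwise the point lies in $E_{\mu(o)}$, which was inserted.

The trail has fewer than $N$ special vertices. So at most $2N+2$ of the disks $D_s$ are inserted, and the rest of the trail up to $\ell_p$ splits into $O(N)$ single vertices and subpaths of wires. There are at most $\Delta$ partners, at most $\Delta$ hosts, and at most one absorber. ∎

### 4.3 Some Trail Is Short

**Lemma 13.** *There are absolute constants $N$ and $\gamma$ such that, if $\beta<\gamma b$ and $\delta$ is small enough, some $w\in W$ is not abandoned.*

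*Proof.* Every vertex of $Z$ on a trail is adjacent to $w$ or to a partner. A trail therefore contains at most $M=\Delta(\Delta+1)$ vertices of $Z$.

We claim that an edge of $\Gamma$ occurs on the trails of at most $K=(M+1)M^M$ candidates. This constant does not depend on $N$ or $\delta$. Given an edge $e_i$, guess how many of $o_1,\dots,o_i$ lie in $Z$. We recover $w=\ell_0$ by walking backward.

Suppose first that $o_i\notin Z$. Then $\ell_{i-1}$ is its other neighbor. If $i>1$, the edge $e_{i-1}$ is determined as well. This is clear when $\ell_{i-1}$ has degree $2$. Otherwise, by (5), $e_{i-1}$ is an edge at $\ell_{i-1}$ whose front point is within $1/10$ of $\mathrm{bk}(e_i)$. Two such edges would come from disks of $B$ whose centers are within $2/5$. Then $\ell_{i-1}$ would be crowded, and the trail would have been abandoned there.

Suppose instead that $o_i\in Z$. We guess $e_{i-1}$, or we guess $w$ if $i=1$. There are at most $\Delta^2+\Delta=M$ possibilities.

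After passing the guessed number of vertices of $Z$, we are in the component of $\Gamma-Z$ that contains $w$. In case 2 of Lemma 10 this determines $w$. In case 1 we continue backward until we reach a vertex of degree one, which must be $w$. This proves the claim.

Consequently, each vertex lies on at most $\Delta K$ trails. At most $2\Delta^2\beta$ vertices are unsafe, so at most $4\Delta^3K\beta$ candidates are abandoned because of an unsafe vertex. At most $\Delta Kb/N$ are abandoned because their trails contain $N$ special vertices.

Take $N=20\Delta^3K$ and $\gamma=1/(80\Delta^5K)$. Then at most $b/(10\Delta^2)<|W|$ candidates are abandoned. ∎

## References

- **[AP02]** P. K. Agarwal and C. M. Procopiuc. Exact and approximation algorithms for clustering. *Algorithmica*, 2002.
- **[BC26]** R. Browne and H.-C. Chang. Single-criteria metric $r$-dominating set problem via minor-preserving support. arXiv:2604.00219, 2026.
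- **[BFM22]** S. Bandyapadhyay, Z. Friggstad, and R. Mousavi. Parameterized approximation algorithms for $k$-center clustering and variants. *AAAI*, 2022.
- **[CH12]** T. M. Chan and S. Har-Peled. Approximation algorithms for maximum independent set of pseudo-disks. *Discrete & Computational Geometry*, 2012.
- **[FG88]** T. Feder and D. H. Greene. Optimal algorithms for approximate clustering. *STOC*, 1988.
- **[Gon85]** T. F. Gonzalez. Clustering to minimize the maximum intercluster distance. *Theoretical Computer Science*, 1985.
- **[GP10]** M. Gibson and I. A. Pirwani. Algorithms for dominating set in disk graphs: breaking the $\log n$ barrier. *ESA*, 2010.
- **[HM85]** D. S. Hochbaum and W. Maass. Approximation schemes for covering and packing problems in image processing and VLSI. *Journal of the ACM*, 1985.
- **[HN79]** W.-L. Hsu and G. L. Nemhauser. Easy and hard bottleneck location problems. *Discrete Applied Mathematics*, 1979.
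- **[HS85]** D. S. Hochbaum and D. B. Shmoys. A best possible heuristic for the $k$-center problem. *Mathematics of Operations Research*, 1985.
- **[KMSV98]** S. Khanna, R. Motwani, M. Sudan, and U. Vazirani. On syntactic versus computational views of approximability. *SIAM Journal on Computing*, 1998.
- **[Lov70]** L. Lovász. A generalization of Kőnig's theorem. *Acta Mathematica Academiae Scientiarum Hungaricae*, 1970.
- **[LT80]** R. J. Lipton and R. E. Tarjan. Applications of a planar separator theorem. *SIAM Journal on Computing*, 1980.
- **[MR10]** N. H. Mustafa and S. Ray. Improved results on geometric hitting set problems. *Discrete & Computational Geometry*, 2010.
- **[NSS20]** V. Nagarajan, B. Schieber, and H. Shachnai. The Euclidean $k$-supplier problem. *Mathematics of Operations Research*, 2020.
- **[PR08]** E. Pyrga and S. Ray. New existence proofs for $\varepsilon$-nets. *SoCG*, 2008.
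- **[RR20]** R. Raman and S. Ray. Constructing planar support for non-piercing regions. *Discrete & Computational Geometry*, 2020.

## A Missing Proofs

### A.1 Euclidean $k$-Center: Proof of Theorem 1

Assume $n>k$, so that the optimal radius is positive. It is the radius of the smallest enclosing disk of two or three input points. For each of these $O(n^3)$ values, scale it to $1$ and run the local search. Return the solution for the smallest value at which the search ends with at most $k$ disks.

By Theorem 2, this value is at most the optimal radius. All returned disks have radius at most $2-\delta$ times this value.

It remains to bound the running time. For a fixed radius, the input points in any disk also lie in a disk of that radius that is centered at an input point or has two input points on its boundary. Replacing inserted disks by these $O(n^2)$ canonical disks preserves the validity and cost of a move.

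Thus there are $n^{O(C)}$ choices of explicit disks and tracks, and each choice determines the change in cost. Condition (M1) is checked directly. Condition (M2) is checked by dynamic programming along the track, with the current disk $o_i$ as the state. All geometric tests are algebraic predicates of constant degree.

The initial cost is $n$, and each move lowers it by at least $\lambda$. So there are at most $n/\lambda$ moves. ∎

### A.2 Leaning: Proof of Lemma 5

Let $z$ be the point reached by moving distance $2\eta$ from $m$ in the direction $p-q$, or in any direction if $p=q$. Then $|z-p|\le1-2\eta$ and $|z-m|=2\eta$. So $\mathsf D(z,2-\eta)$ contains both required disks, and we take $L_\eta(p,q)=\mathsf D(z,2-\delta)$.

For the second statement, put $v=y-q$ and $v'=q-m$. From $2-3\eta\le|v+v'|\le1+\eta+|p-q|/2$ we get $|p-q|\ge2-8\eta$. By the parallelogram law,
$$|v-v'|^2\le2(1+\eta)^2+2-(2-3\eta)^2\le16\eta .$$
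Finally, $v-v'=y-\tfrac12(3q-p)$. ∎

### A.3 Self-Contact: Proof of Lemma 11

Take $c=(0,0)$ and $u=(1,0)$. The pairs $(p,u')$ range over a compact set. It therefore suffices to rule out that the distances in (a) and (b) are both at least $2$ while those in (c) and (d) are both at least $3$.

Suppose this happens. Write $x=(x_1,x_2)$, $y=(y_1,y_2)$, and $s=y_1+1$. The four inequalities give
$$x_1^2+x_2^2\ge3+2|x_1|,\qquad s^2+y_2^2\ge5+4|s|.\tag{6}$$
In particular $|y|^2\ge6+4|s|-2s$. On the other hand,
$$2|x|^2+|y|^2=3|p|^2+6\le18 .$$
Combining these bounds yields
$$2|x_1|+2|s|-s\le3.\tag{7}$$
Hence $|x_1|\le3/2$ and $-1\le s\le3$. Substituting into (6) shows that $|x_2|\ge\sqrt3$ and $|y_2|\ge\sqrt5$. Since $|x-y|=3<2\sqrt3$, the numbers $x_2$ and $y_2$ have the same sign.

Inequality (7) also gives
$$|y_1-x_1|\le|s-1|+|x_1|\le5/2 .$$
Indeed, for $s\ge0$ the middle expression is at most $|s-1|+(3-s)/2$. For $s<0$ it is at most $1+|s|+(3-3|s|)/2$.

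Therefore $|y_2-x_2|\ge\sqrt{9-25/4}>1$. As $p=(2x+y)/3$, the second coordinate of $p$ has absolute value greater than $\sqrt3+1/3>2$. This contradicts $|p|\le2$. ∎
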